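\documentclass[12pt,reqno]{amsart}

\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\numberwithin{equation}{section}

\newcommand{\dd}{\,\mathrm{d}}
\renewcommand{\epsilon}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\cl}{\mathrm{cl}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title[Lieb--Thirring inequalities beyond the one-dimensional constant]{Lieb--Thirring inequalities\\ beyond the one-dimensional constant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
	We compare the sum of the negative eigenvalues of a Schr\"odinger operator with its semiclassical phase space integral. On the line the optimal ratio is $2/\sqrt3$, and this has also been the best bound in dimensions two and three. We show that in every dimension $d\geq2$ the ratio is at most $(1+\sqrt{5/3})/2<2/\sqrt3$. The conjectured value one in dimension three remains open.
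\end{abstract}


\maketitle


\section{Introduction and main results}\label{sec:main}

This paper concerns the negative eigenvalues of the Schr\"odinger operator
\[
-\Delta-V\qquad\text{in}\ L^2(\R^d)
\]
with an arbitrary real potential $V\in L^{\gamma+d/2}(\R^d)$. Writing $t_\pm:=\max\{0,\pm t\}$, we ask for the smallest constant $R_{\gamma,d}$ such that
\begin{equation}\label{eq:lt}
	\Tr(-\Delta-V)_-^\gamma\leq R_{\gamma,d}\iint_{\R^d\times\R^d}\left(|\xi|^2-V(x)\right)_-^\gamma\,\frac{\dd x\dd\xi}{(2\pi)^d}
\end{equation}
for all such $V$. The phase space integral equals $L^\cl_{\gamma,d}\int_{\R^d}V_+^{\gamma+d/2}\dd x$, where
\[
L^\cl_{\gamma,d}:=\frac{\Gamma(\gamma+1)}{(4\pi)^{d/2}\,\Gamma(\gamma+1+d/2)}\,.
\]

The central case is $\gamma=1$, which enters the proof of stability of matter \cite{LT1}. Lieb and Thirring \cite{LT2} conjectured that $R_{1,d}=1$ for $d\geq3$. Read and Schulz \cite{RS} recently proved that $R_{1,1}=2/\sqrt3$ and deduced that $R_{1,d}\leq2/\sqrt3$ for all $d$. To our knowledge, this is the best available bound for $d=2$ and $d=3$. Since the one-dimensional inequality behind it is sharp, any further progress has to use the additional dimensions. We give an argument that does so.

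Throughout, we abbreviate
\[
c:=\sqrt{5/3}\qquad\text{and}\qquad R_*:=\frac{1+c}{2}\,.
\]
Our results read as follows.

\begin{theorem}\label{main}
	The optimal constants in \eqref{eq:lt} satisfy the following bounds.
	\begin{enumerate}
		\item[(a)] If $d\geq2$ and $\gamma\geq1$, then $R_{\gamma,d}\leq R_*$. In particular, $R_{1,d}<R_{1,1}$.
		\item[(b)] If $d\geq3$ and $\gamma\geq1/2$, then $R_{\gamma,d}\leq2R_*$.
	\end{enumerate}
\end{theorem}

\begin{theorem}\label{mainkin}
	Let $d\geq2$, let $f_1,\ldots,f_N\in H^1(\R^d)$ be orthonormal in $L^2(\R^d)$ and put $\rho:=\sum_j|f_j|^2$. Then
	\[
	\sum_{j=1}^N\int_{\R^d}|\nabla f_j|^2\dd x\geq R_*^{-2/d}\,K^\cl_d\int_{\R^d}\rho^{1+2/d}\dd x\,,
	\]
	where $K^\cl_d:=\frac{4\pi d}{d+2}\,\Gamma(1+d/2)^{2/d}$ is the Thomas--Fermi constant.
\end{theorem}

In numbers, $R_*\approx1.1455$, whereas $2/\sqrt3\approx1.1547$.

We briefly recall the history of the problem and refer to \cite{FLW} for a full account. Weyl asymptotics give $R_{\gamma,d}\geq1$. Laptev and Weidl \cite{LW} proved equality for $\gamma\geq3/2$, and Helffer and Robert \cite{HeRo} proved strict inequality for $\gamma<1$. The method of \cite{LW} is to prove a one-dimensional inequality for operator-valued potentials and then to lift it, one coordinate at a time. It led to the successive bounds $2$ in \cite{HLW}, $\pi/\sqrt3$ in \cite{DLL}, $1.456$ in \cite{FHJN}, $1.44655$ in \cite{CR} and $2/\sqrt3$ in \cite{RS} on $R_{1,d}$. All of these hold for $d=1$ as well, which the bound in Theorem~\ref{main} does not.

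Several sharp results have appeared very recently. The one-dimensional conjecture is proved for $1/2<\gamma<3/2$, including matrix potentials, in \cite{OAI}. Lifting that result gives better bounds than Theorem \ref{main} unless $\gamma$ is close to $1$ in part (a) or close to $1/2$ in part (b). The two-dimensional conjecture is proved for small $\gamma$ in \cite{FI}, and the case of sufficiently large dimensions is settled in \cite{CDL}. In dimension three, inequality \eqref{eq:lt} with $\gamma=1$ and constant one is known for special potentials. These include the harmonic oscillator \cite{dlB} and the shifted Coulomb potential, which was treated by Frank, Helffer and Nicoleau \cite{FHN}. The latter paper was the starting point for this one.

Our proof treats two coordinates at once. By Plancherel's theorem in polar coordinates, the squared $L^2$ norm of a planar density is an \emph{exact} average over directions of a one-dimensional quantity. We write this quantity as an inner product $\langle p,K\rangle$. Here $p$ collects the derivatives of the eigenfunctions, and $K$ is built from the Hilbert transform of their matrix of marginal densities. The theorem of Read and Schulz turns out to say precisely that $\|K\|^2\leq\frac43\|p\|^2$, so the Schwarz inequality recovers the constant $2/\sqrt3$. The new point is a sum rule: $K-p$ is orthogonal to an explicit vector $Z$ with $\|Z-p\|\leq\|p\|$. For nearly optimal potentials this keeps $K$ away from $(2/\sqrt3)\,p$, uniformly in the number of eigenvalues.

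Both auxiliary vectors have precedents. For a single function, $K$ is the nonlinear term in the energy of the Calogero--Moser derivative Schr\"odinger equation \cite{GL}, and the formula for $\|K\|$ is a consequence of Cotlar's identity \cite{Co}. The vector $Z$ is made from the trial functions of Payne, P\'olya and Weinberger \cite{PPW}. These also underlie the commutator identities of Harrell and Stubbe \cite{HS}, which Stubbe \cite{St} applied to \eqref{eq:lt} for $\gamma\geq2$.

We stress that this falls well short of the conjecture $R_{1,3}=1$ and that the numerical gain is modest. Moreover, one bound state already gives $R_{1,2}\geq1.074$ numerically. A proof of the conjecture must therefore distinguish between two and three dimensions, which ours does not.


\section{Initial reductions}\label{sec:reductions}

The core of the paper is an estimate for a planar density formed from the eigenfunctions, stated as Theorem \ref{thm:density} below. This section derives Theorems \ref{main} and \ref{mainkin} from it. It contains
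\begin{itemize}
	\item the reduction of both theorems to the bound $R_{1,d}\leq R_*$ (Subsection \ref{sec:gammaone}),
	\item a virial relation for nearly optimal potentials (Subsection \ref{sec:scaling}), and
	\item the elimination of all but two coordinates (Subsection \ref{sec:planar}).
\end{itemize}


\subsection{Reduction to the exponent one}\label{sec:gammaone}

Assume that $R_{1,d}\leq R_*$ for all $d\geq2$. By the theorem of Aizenman and Lieb \cite{AL}, $R_{\gamma,d}$ is nonincreasing in $\gamma$. This gives part (a) of Theorem \ref{main} and reduces part (b) to $\gamma=1/2$.

For that exponent we use the inequality of Hundertmark, Laptev and Weidl \cite{HLW},
\[
\Tr\Bigl(-\frac{d^2}{dt^2}-W\Bigr)_-^{1/2}\leq\frac12\int_\R\Tr W(t)\dd t\,,
\]
where $W$ takes values in the nonnegative trace class operators on a separable Hilbert space. We choose $W(t)=(-\Delta_{\R^{d-1}}-V(t,\cdot))_-$. For $d\geq3$ the variational principle yields
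\begin{align*}
	\Tr(-\Delta-V)_-^{1/2}&\leq\frac12\int_\R\Tr(-\Delta_{\R^{d-1}}-V(t,\cdot))_-\dd t\\
	&\leq\frac12\,R_*\,L^\cl_{1,d-1}\int_{\R^d}V_+^{(d+1)/2}\dd x\,.
\end{align*}
Since $L^\cl_{1,d-1}=4L^\cl_{1/2,d}$, this is part (b).

In the setting of Theorem \ref{mainkin}, we have $\rho\in L^{1+2/d}(\R^d)$ by Sobolev's embedding. For $a>0$, the variational principle with $V=a\rho^{2/d}$ gives
\[
\sum_{j=1}^N\int_{\R^d}|\nabla f_j|^2\dd x\geq\bigl(a-R_*L^\cl_{1,d}\,a^{1+d/2}\bigr)\int_{\R^d}\rho^{1+2/d}\dd x\,.
\]
The maximum of the prefactor over $a$ is $R_*^{-2/d}K^\cl_d$, which proves Theorem \ref{mainkin}.
\qed


\subsection{Admissible potentials}\label{sec:admissible}

From now on $d\geq2$ is fixed and $R:=R_{1,d}$. This number is finite by \cite{LT2}. We call $V$ \emph{admissible} if it is nonnegative, bounded and compactly supported, and if $H:=-\Delta-V$ has a negative eigenvalue.

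For such $V$ there are finitely many negative eigenvalues $-E_1,\ldots,-E_N$, counted with multiplicity. We choose corresponding real orthonormal eigenfunctions $u_1,\ldots,u_N\in H^2(\R^d)$. Since $u_j=(-\Delta+E_j)^{-1}Vu_j$, both $u_j$ and $\nabla u_j$ decay exponentially. We write $x=(y,z)\in\R^2\times\R^{d-2}$, where $z$ is absent if $d=2$, and put
\[
S:=\sum_{j=1}^NE_j\,,\qquad T:=\sum_{j=1}^N\int_{\R^d}|\nabla_yu_j|^2\dd x\,,\qquad I:=L^\cl_{1,d}\int_{\R^d}V^{1+d/2}\dd x\,.
\]
All three numbers are positive. We claim that
\begin{equation}\label{eq:sup}
	R=\sup\{S/I:\ V\ \text{admissible}\}\,.
\end{equation}
Indeed, $\Tr(-\Delta-V)_-$ is the supremum of $\sum_j\int(V|f_j|^2-|\nabla f_j|^2)\dd x$ over finite $L^2$-orthonormal families in $H^1(\R^d)$. Thus it does not decrease when $V$ is replaced by $V_+$. By monotone convergence, its value for $V_+$ is the limit of its values for $\min\{V_+,n\}\mathbf 1_{\{|x|\leq n\}}$. This proves \eqref{eq:sup}.


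\subsection{Scaling}\label{sec:scaling}

Dilations in the variable $y$ determine the ratio $T/S$ for nearly optimal potentials.

\begin{lemma}\label{lem:virial}
	Along any sequence of admissible potentials with $S/I\to R$, we have $T/S\to1$.
\end{lemma}

\begin{proof}
	For $\lambda>0$, the operator $-\lambda\Delta_y-\Delta_z-V$ is unitarily equivalent to $-\Delta-V(\sqrt\lambda\,y,z)$, whose phase space integral is $I/\lambda$. Using $u_1,\ldots,u_N$ as trial functions, we obtain
	\[
	S+T-\lambda T\leq\Tr(-\lambda\Delta_y-\Delta_z-V)_-\leq RI/\lambda\,.
	\]
	The choice $\lambda=(S+T)/(2T)$ gives $(S+T)^2\leq4RIT$. In terms of $r:=T/S$ this reads
	\[
	1+\frac{(r-1)^2}{4r}\leq\frac{RI}{S}\,.
	\]
	The right side tends to one, and therefore so does $r$.
\end{proof}


\subsection{Relation to a planar density}\label{sec:planar}

For $y\in\R^2$ we define the real symmetric $N\times N$ matrix $\varrho(y)$ by
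\[
\varrho_{jk}(y):=\int_{\R^{d-2}}u_j(y,z)\,u_k(y,z)\dd z\,,
\]
which means $u_j(y)u_k(y)$ if $d=2$. Its entries belong to $L^1(\R^2)$. We put
\[
P:=\int_{\R^2}\Tr\varrho(y)^2\dd y\,.
\]

\begin{lemma}\label{lem:planar}
	For every admissible $V$, we have $(S+T)^2\leq8\pi IP$.
\end{lemma}

\begin{proof}
	In $L^2(\R^{d-2})$ consider the operators
	\[
	h_y:=-\Delta_z-V(y,\cdot)\qquad\text{and}\qquad g_y:=\sum_{j=1}^N|u_j(y,\cdot)\rangle\langle u_j(y,\cdot)|\,.
	\]
	Then $g_y\geq0$ and $\Tr g_y^2=\Tr\varrho(y)^2$. The eigenvalue equations and the Schwarz inequality give
	\begin{align*}
		S+T&=\sum_{j=1}^N\int_{\R^d}\bigl(Vu_j^2-|\nabla_zu_j|^2\bigr)\dd x\\
		&\leq\int_{\R^2}\Tr\bigl((h_y)_-\,g_y\bigr)\dd y\leq\Bigl(\int_{\R^2}\Tr(h_y)_-^2\dd y\Bigr)^{1/2}P^{1/2}\,.
	\end{align*}
	For $d\geq3$ we have $R_{2,d-2}=1$ by \cite{LW}, so
	\[
	\Tr(h_y)_-^2\leq L^\cl_{2,d-2}\int_{\R^{d-2}}V(y,z)^{1+d/2}\dd z\,.
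	\]
	For $d=2$ the operator $h_y$ is the number $-V(y)$, and the same bound holds with $L^\cl_{2,0}=1$. It remains to note that $L^\cl_{2,d-2}=8\pi L^\cl_{1,d}$.
\end{proof}


\subsection{Reduction to a theorem about the planar density}\label{sec:reduction}

In view of Lemma \ref{lem:planar}, we need an upper bound on $P$. The Read--Schulz constant corresponds to the bound $2\pi P\leq(2/\sqrt3)\,T$. The following estimate is stronger in the regime singled out by Lemma \ref{lem:virial}.

\begin{theorem}\label{thm:density}
	For every admissible $V$, we have
	\begin{equation}\label{eq:density}
		2\pi P\leq\frac{3}{2c}\,T-\frac{(c-1)^2}{4c}\,S\,.
	\end{equation}
\end{theorem}

To see that this implies $R\leq R_*$, we insert \eqref{eq:density} into Lemma \ref{lem:planar}. With $r=T/S$ we find
\[
\frac SI\leq\frac{4}{(1+r)^2}\left(\frac{3r}{2c}-\frac{(c-1)^2}{4c}\right).
\]
By \eqref{eq:sup} there is a sequence of admissible potentials along which the left side tends to $R$. By Lemma \ref{lem:virial}, $r\to1$ along this sequence. Since $5-c^2=2c^2$, we conclude that
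\[
R\leq\frac{6-(c-1)^2}{4c}=\frac{2c^2+2c}{4c}=R_*\,.
\]
Thus only Theorem \ref{thm:density} is left to prove.


\section{Proof of Theorem~\ref{thm:density}}\label{sec:proof}

We fix an admissible $V$. For $\omega\in\Sph^1\subset\R^2$, let $\omega^\perp$ be its rotation by a right angle. We introduce the matrix of marginal densities
\[
Q_\omega(t):=\int_\R\varrho(t\omega+s\omega^\perp)\dd s\,,\qquad t\in\R\,,
\]
and the quantities
\[
Y_\omega:=\frac14\int_\R|\tau|\,|\widehat{Q_\omega}(\tau)|^2\dd\tau\,,\qquad T_\omega:=\sum_{j=1}^N\int_{\R^d}|\omega\cdot\nabla_yu_j|^2\dd x\,.
\]
Here $|\cdot|$ denotes the Hilbert--Schmidt norm of a matrix, and $\hat f(\xi):=\int f(x)e^{-i\xi\cdot x}\dd x$ in any dimension. We will establish the following bound in each direction separately.

\begin{proposition}\label{prop:direction}
	For all $\omega\in\Sph^1$, we have
	\begin{equation}\label{eq:direction}
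		2c\,Y_\omega\leq3\,T_\omega-\frac{(c-1)^2}{4}\,S\,.
	\end{equation}
\end{proposition}

The link to $P$ is the next formula, which is Plancherel's theorem for the Radon transform.

\begin{lemma}\label{lem:representation}
	We have
	\[
	\int_{\Sph^1}Y_\omega\,\frac{\dd\omega}{2\pi}=\pi P\qquad\text{and}\qquad\int_{\Sph^1}T_\omega\,\frac{\dd\omega}{2\pi}=\frac T2\,.
	\]
\end{lemma}

\begin{proof}
	By Fubini's theorem, $\widehat{Q_\omega}(\tau)=\hat\varrho(\tau\omega)$. The map $(\tau,\omega)\mapsto\tau\omega$ covers $\R^2\setminus\{0\}$ twice, with Jacobian $|\tau|$. Hence
	\[
	\int_{\Sph^1}Y_\omega\dd\omega=\frac12\int_{\R^2}|\hat\varrho(\xi)|^2\dd\xi=\frac{(2\pi)^2}{2}\,P\,.
	\]
	This is the first identity. The second one holds because the mean of $(\omega\cdot v)^2$ over $\omega\in\Sph^1$ is $|v|^2/2$ for every $v\in\R^2$.
\end{proof}

Averaging \eqref{eq:direction} over $\omega$ and dividing by $c$, we obtain \eqref{eq:density}. It therefore suffices to prove Proposition \ref{prop:direction}.

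We will use the following sharp inequality of Read and Schulz \cite[Proposition~4]{RS}. Let $\mathcal H$ be a separable Hilbert space, let $\psi_1,\ldots,\psi_N\in H^1(\R;\mathcal H)$ be orthonormal in $L^2(\R;\mathcal H)$, and let $Q(t)$ be the Gram matrix of the vectors $\psi_1(t),\ldots,\psi_N(t)$. Then
\begin{equation}\label{eq:rs}
	\sum_{j=1}^N\int_\R\|\psi_j'(t)\|_{\mathcal H}^2\dd t\geq\frac{\pi^2}{4}\int_\R\Tr Q(t)^3\dd t\,.
\end{equation}
(In \cite{RS} this is stated for $\sum_j|\psi_j(t)\rangle\langle\psi_j(t)|$, which has the same nonzero eigenvalues as $Q(t)$.)

\begin{proof}[Proof of Proposition \ref{prop:direction}]
	We fix $\omega$ and write $Q:=Q_\omega$. We use $t:=\omega\cdot y$ as the first of a system of orthonormal coordinates on $\R^d$, and regard $u_j$ as a function $\psi_j\in H^1(\R;\mathcal H)$ with $\mathcal H=L^2(\R^{d-1})$. Then
	\[
	Q_{jk}(t)=\langle\psi_j(t),\psi_k(t)\rangle_{\mathcal H}\qquad\text{and}\qquad\int_\R Q(t)\dd t=\mathbf 1\,.
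	\]
	The functions $\psi_j$ are bounded, and $\psi_j$, $\psi_j'$ and $t\psi_j$ are square integrable. Consequently, the entries of $Q$ belong to $H^1(\R)\cap L^1(\R)$, and those of $tQ$ to $L^1(\R)\cap L^2(\R)$.

	\medskip

	\emph{Step 1. The quantity $Y_\omega$ as an inner product.} Let
	\begin{equation}\label{eq:defM}
		M(t):=\lim_{\epsilon\to0}\int_{|t-s|>\epsilon}\frac{Q(s)}{t-s}\dd s\,,
	\end{equation}
	where the limit exists in $L^2(\R)$. The matrix $M(t)$ is real and symmetric, and $\hat M(\tau)=-i\pi(\sgn\tau)\hat Q(\tau)$. In particular, the entries of $M$ belong to $H^1(\R)$ and are bounded.

	In the real Hilbert space $L^2(\R^d;\R^N)$ we define the vectors $p$ and $K$ by
	\[
	p_j:=-\partial_tu_j\,,\qquad K_j:=\sum_{k=1}^NM_{jk}(t)\,u_k\,,\qquad j=1,\ldots,N\,.
	\]
	Then $\|p\|^2=T_\omega$. By the symmetry of $M$,
	\[
	\langle p,K\rangle=-\int_\R\sum_{j,k}M_{jk}\langle\psi_j',\psi_k\rangle_{\mathcal H}\dd t=-\frac12\int_\R\Tr(MQ')\dd t=\frac12\int_\R\Tr(M'Q)\dd t\,.
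	\]
	The Fourier transform of $M'$ is $\pi|\tau|\hat Q(\tau)$, so Plancherel's theorem gives
	\begin{equation}\label{eq:pK}
		\langle p,K\rangle=Y_\omega\,.
	\end{equation}

	\medskip

	\emph{Step 2. The norm of $K$.} The function $G:=\pi Q+iM$ has entries in $H^1(\R)$, and $\hat G(\tau)=\pi(1+\sgn\tau)\hat Q(\tau)$ is integrable and vanishes for $\tau<0$. The Fourier transform of $\Tr G^3$ is a sum of triple convolutions of entries of $\hat G$, so it vanishes for $\tau<0$ as well. It is continuous, because $\Tr G^3\in L^1(\R)$. Therefore it vanishes at $\tau=0$, that is, $\int_\R\Tr G^3\dd t=0$. Taking the real part and using the cyclicity of the trace, we find
	\[
	\int_\R\bigl(\pi^3\Tr Q^3-3\pi\Tr(MQM)\bigr)\dd t=0\,.
	\]
	Together with \eqref{eq:rs}, this shows that
	\begin{equation}\label{eq:KK}
		\|K\|^2=\int_\R\Tr(MQM)\dd t=\frac{\pi^2}{3}\int_\R\Tr Q^3\dd t\leq\frac43\,T_\omega\,.
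	\end{equation}

	\medskip

	\emph{Step 3. Two sum rules.} We introduce the real symmetric matrices
	\[
	\Lambda:=\operatorname{diag}(E_1,\ldots,E_N)\,,\qquad X:=\int_\R t\,Q(t)\dd t\,,\qquad C:=\tfrac12(\Lambda X+X\Lambda)\,,
	\]
	and the vector $Z\in L^2(\R^d;\R^N)$ with components
	\begin{equation}\label{eq:defZ}
		Z_j:=\sum_{k=1}^N(t\Lambda-C)_{jk}\,u_k=E_j\,t\,u_j-\frac12\sum_{k=1}^N(E_j+E_k)X_{jk}\,u_k\,.
	\end{equation}
	We claim that
	\begin{equation}\label{eq:sumrules}
		\langle p,Z\rangle=\langle K,Z\rangle=\frac S2\,.
	\end{equation}
	For $p$, the symmetry of $t\Lambda-C$ and an integration by parts give
	\[
	\langle p,Z\rangle=-\frac12\int_\R\Tr\bigl((t\Lambda-C)Q'\bigr)\dd t=\frac12\int_\R\Tr(\Lambda Q)\dd t=\frac S2\,.
	\]
	There are no boundary terms, since $Q$, $tQ$ and their derivatives are integrable.

	For $K$, we use \eqref{eq:defM} and $Q,tQ\in L^2(\R)$ to write
	\begin{align*}
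		\langle K,Z\rangle&=\int_\R\Tr\bigl((t\Lambda-C)M(t)Q(t)\bigr)\dd t\\
		&=\lim_{\epsilon\to0}\iint_{|t-s|>\epsilon}\frac{t\Tr(\Lambda Q(s)Q(t))-\Tr(CQ(s)Q(t))}{t-s}\dd s\dd t\,.
	\end{align*}
	For each $\epsilon>0$ the double integral converges absolutely. If $B$ is any real symmetric matrix, then transposition shows that $\Tr(BQ(s)Q(t))$ is symmetric in $s$ and $t$. We average the integrand with its value at the exchanged variables. The term with $C$ cancels, and $t/(t-s)$ is replaced by $1/2$. Hence
	\[
	\langle K,Z\rangle=\frac12\iint_{\R\times\R}\Tr(\Lambda Q(s)Q(t))\dd s\dd t=\frac12\Tr\Lambda\,,
	\]
	where we used $\int_\R Q\dd t=\mathbf 1$ twice. This proves \eqref{eq:sumrules}.

	\medskip

	\emph{Step 4. The norm of $Z$.} It is only here that the eigenvalue equation enters. By the decay of $u_j$, the function $tu_j$ and its Laplacian are square integrable. Thus $tu_j$ lies in the domain $H^2(\R^d)$ of $H$, and
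	\begin{equation}\label{eq:commutator}
		(H+E_j)(tu_j)=-2\partial_tu_j=2p_j\,.
	\end{equation}
	The function
	\[
	w_j:=tu_j-\sum_{k=1}^NX_{jk}\,u_k
	\]
	belongs to $H^2(\R^d)$ and is orthogonal to $u_1,\ldots,u_N$. These span the negative spectral subspace of $H$, so
	\begin{equation}\label{eq:positive}
		\langle w_j,Hw_j\rangle\geq0\,.
	\end{equation}
	Let $v_j:=\frac12\sum_k(E_j-E_k)X_{jk}u_k$. Then \eqref{eq:commutator} and \eqref{eq:defZ} become
	\[
	p_j=v_j+\tfrac12(H+E_j)w_j\qquad\text{and}\qquad Z_j=v_j+E_jw_j\,.
	\]
	Since $v_j$ is orthogonal to both $w_j$ and $Hw_j$, we obtain
	\[
	2\langle p_j,Z_j\rangle-\|Z_j\|^2=\|v_j\|^2+E_j\langle w_j,Hw_j\rangle\,.
	\]
	The right side is nonnegative by \eqref{eq:positive}. Summing over $j$ and recalling \eqref{eq:sumrules}, we arrive at
	\begin{equation}\label{eq:ZZ}
		\|Z\|^2\leq2\langle p,Z\rangle=S\,.
	\end{equation}

	\medskip

	\emph{Step 5. Conclusion.} Let $b:=(c-1)/2$. We expand a square and insert \eqref{eq:pK}, \eqref{eq:KK}, \eqref{eq:sumrules} and \eqref{eq:ZZ}:
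	\begin{align*}
		0&\leq\|K-cp+bZ\|^2\\
		&=\|K\|^2-2c\,\langle p,K\rangle+c^2\|p\|^2+2b\,\langle K-cp,Z\rangle+b^2\|Z\|^2\\
		&\leq\Bigl(\frac43+c^2\Bigr)T_\omega-2c\,Y_\omega-b\,(c-1)\,S+b^2S\\
		&=3\,T_\omega-2c\,Y_\omega-\frac{(c-1)^2}{4}\,S\,.
	\end{align*}
	This is \eqref{eq:direction}. The proofs of Theorems \ref{thm:density}, \ref{main} and \ref{mainkin} are now complete.
\end{proof}


\subsection*{AI declaration}

This paper, including its proofs, was produced by an AI system. It has not been independently checked.


\end{document}
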